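\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\V}{\mathbb V}\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}\newcommand{\Hs}{\mathcal H_{\mathrm{sph}}}
\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
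\newcommand{\sB}{\mathsf B}\newcommand{\sD}{\mathsf D}\newcommand{\sE}{\mathsf E}
\newcommand{\p}{\mathfrak p}
\newcommand{\bD}{\bar\Delta}\newcommand{\bN}{\bar\nabla}\newcommand{\bJ}{\bar J}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\SBim}{SBim}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Quantum tame Betti Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the tamely ramified local case of quantum Betti geometric Langlands for a simple and simply connected group. The universal monodromic Hecke category of the centrally extended loop group of the dual group is monoidally equivalent to a $q$-deformation of the category of coherent sheaves on the Steinberg stack. This deformation consists of the endofunctors of the universal quantum category $\cO$ which are linear over quantum Harish-Chandra bimodules.

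The equivalence holds over $\Z[q^{\pm1/d}]$ and over every field, with no restriction on the characteristic or on the value of $q$. It deforms the equivalences of Bezrukavnikov and Dhillon--Taylor. As a step in the proof, we establish the quantum $K$-theoretic Satake equivalence over $\Z[q^{\pm 1/d}]$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Let $G\supset B$ be a simple and simply connected group with a Borel subgroup, and let $\check G$ be the Langlands dual group. The tamely ramified local geometric Langlands correspondence identifies monodromic sheaves on the affine flag variety of $\check G$ with coherent sheaves on the Steinberg stack
$$\St=B/B\times_{G/G}B/B.$$
For unipotent monodromy this is a theorem of Bezrukavnikov \cite{Be}. Ben-Zvi--Nadler \cite{BN} conjectured a version in which the monodromy varies over a maximal torus of $G$, and Dhillon--Taylor \cite{DT2} proved it with integral coefficients.

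Both sides admit one further parameter. The loop group has a central extension, and sheaves may have monodromy along its center. The groups $G$ and $B$ deform to quantum groups. The quantum Betti Langlands program \cite{BN,BBJ} predicts that these two deformations match. In this article we prove this for the affine Hecke category. The quantum parameter is a variable throughout, so generic values, all roots of unity and all characteristics are treated together.

Our starting point is the universal Koszul duality of Eberhardt--Eteve \cite{EE1}, which describes the deformed automorphic side by $K$-theory Soergel bimodules. We give such a description of the quantum group side. In the spherical case, this was asked for in \cite[Section 1.8.2]{EE1} and \cite{EE2}.

\subsection{The affine Hecke category}\label{sec:introhecke}
Let $X\supset\Phi$ be the weight lattice and the root system of $G$, with Weyl group $W$. Let $(-,-)$ be the invariant form for which short roots have square length $2$. Fix a positive multiple $d$ of $|X/\Z\Phi|^2$ and put
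$$A=\Z[v^{\pm1}],\qquad q=v^d,\qquad R=A[X],\qquad Z=R^W.$$
The extended affine Weyl group $W_e=X\rtimes W$ acts on $R$, where translations act by
$$t_\lambda(e^\mu)=q^{-2(\lambda,\mu)}e^\mu.$$
Write $R=\Z[\widehat X]$ with $\widehat X=X\oplus\Z\epsilon$ and $e^\epsilon=v$. Let $\vartheta$ be the highest short root. Adding the simple root $2d\epsilon-\vartheta$, with coroot $-\vartheta^\vee$, gives a Kac--Moody root datum $\cD$ on $\widehat X$ which is free and of simply-connected type. The dual datum $\widehat\cD$ belongs to a central extension of the neutral component of the loop group of $\check G$, and $v$ is the monodromy along the center. The main results of \cite{EE1} are monoidal equivalences
\begin{equation}\label{eq:EE}
\cH^{\mathrm{mon}}_{\widehat\cD}\simeq\Ch^b(\SBim_\cD)\simeq\cH^K_\cD
\end{equation}
between the universal monodromic Hecke category, complexes of $K$-theory Soergel bimodules and the $K$-theoretic Hecke category.

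We denote by $\cH$ the extension of this category by the elements of length zero in $W_e$. It is graded by $X/\Z\Phi$, and \eqref{eq:EE} is its neutral component $\cH^0$. Restricting bimodules to $Z$ on the left, or on both sides, gives the parabolic versions $\cN$ and $\Hs$. The category $\cN$ is an $(\Hs,\cH)$-bimodule.

\subsection{The quantum Steinberg category}
Let $\Rep_qG$ and $\Rep_qB$ be the categories of integrable modules over the divided power forms of the quantum groups, with coefficients in $A$. Sheaves on $G/G$ deform to \emph{quantum Harish-Chandra bimodules}, that is, modules in $\Rep_qG$ over the reflection equation algebra. Sheaves on $B/B$ deform to the Drinfeld center $\cO$ of $\Rep_qB$. This is the category $\cO$ of Gaitsgory's mixed quantum group \cite{Ga}, with highest weights deformed over $R$; compare \cite{KS}. We write
$$\cS=\Perf_q(G/G)\qquad\text{and}\qquad\cM=\Perf_q(B/B)$$
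for the thick subcategories of the derived categories generated by the free bimodules and by the Verma modules, respectively. The monoidal category $\cS$ acts on $\cM$.

By Ben-Zvi--Nadler--Preygel \cite{BNP}, over a field of characteristic zero $\Coh(\St)$ is the category of exact $\Perf(G/G)$-linear endofunctors of $\Perf(B/B)$. This description makes sense for all $q$.

\begin{definition*}
The \emph{quantum Steinberg category} $\Coh_q(\St)=\End_\cS(\cM)$ is the monoidal $\infty$-category of exact $\cS$-linear endofunctors of $\cM$, written on the right.
\end{definition*}

\subsection{Soergel-theoretic descriptions}
We first describe $\cS$ and $\cM$.

\begin{theorem*}[Theorems \ref{thm:O} and \ref{thm:satake}]
There is a monoidal equivalence $\cS\simeq\Hs$ and a compatible equivalence of module categories $\cM\simeq\cN$. The first identifies summands of free bimodules on tilting modules with spherical Soergel bimodules. The second sends Verma modules to Wakimoto objects.
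\end{theorem*}

By \cite{EE2}, the components of $\Hs$ are categories of $K$-motives on partial flag varieties for $\cD$. If $G$ is simply-laced, these are the components of the affine Grassmannian. So $\cS\simeq\Hs$ is the quantum $K$-theoretic Satake equivalence predicted by Cautis--Kamnitzer \cite{CK}, in the form proposed in \cite{EE1,EE2}. For the other groups, $\cD$ is of twisted affine type.

The proof has three main ingredients. First, we compute the derived global sections of $\cO_q(B)$ by letting Demazure functors act on Hochschild homology, see Theorem \ref{thm:sections}. Second, we construct a Whittaker functor $\V$ on $\cO$ over $A$. A calculation with the $q$-exponential shows that it descends from $R$ to $Z$, which yields a monoidal functor on $\cS$, see Theorem \ref{thm:monoidal}. Third, we show that a category with such a functor is determined by conditions in codimension at most two in $\operatorname{Spec}R$, see Proposition \ref{prop:comparison}.

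\subsection{Quantum tame Betti Langlands duality}
A double centralizer theorem for the bimodule $\cN$ now gives our main result. A subscript $\Lambda$ denotes extension of scalars.

\begin{theorem*}[Theorem \ref{thm:main}]
For every regular Noetherian $A$-algebra $\Lambda$, there is a monoidal equivalence
$$\cH_\Lambda\simeq\Coh_q(\St)_\Lambda=\End_{\cS_\Lambda}(\cM_\Lambda).$$
In particular, $\cH^{\mathrm{mon}}_{\widehat\cD}$ and $\cH^K_\cD$ are both equivalent to the neutral component of $\Coh_q(\St)$.
\end{theorem*}

\subsection{Specialization}
One may take for $\Lambda$ any field, with any nonzero value of $v$. For $v=1$ and $\Lambda$ a field of characteristic zero, the right-hand side is $\Coh(\St)$. At $v=1$, equivalences of all three kinds were proved over $\Z$, for all reductive groups, by Dhillon--Taylor \cite{DT1,DT2}, following \cite{AB,Be,BR}. We do not compare their functors with ours.

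For $q\neq1$, Cautis--Kamnitzer \cite{CK} proved the Satake equivalence for $\mathrm{SL}_n$ over $\mathbb C(q)$; see also Elias \cite{El}. At complex roots of unity, subject to conditions on the order, Losev \cite{Lo} and Situ \cite{Si} described blocks of category $\cO$, and Vu \cite{Vu} related completed Harish-Chandra bimodules to affine Soergel bimodules. Yang \cite{Ya} realized the undeformed category $\cO$ by twisted Whittaker sheaves. The additive analogues in characteristic zero are due to Bezrukavnikov--Finkelberg \cite{BF} and Dodd \cite{Do}.

We use several ideas from earlier work. Comparing categories through Whittaker reduction goes back to \cite{BF,Do}, and our functor is an integral version of a construction of Sevostyanov \cite{Se}. Its Weyl group symmetry is a form of the dynamical Weyl group \cite{EV}. The reduction to small codimension follows \cite{AJS,Fi,Lo}. Passing from $\cN$ to its endofunctors, and convolving with very long costandard objects in order to do so, is the strategy of \cite{Be,DT2}.

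\subsection{Further directions}
The category $\cH$ supplies the Hecke operators at points of tame ramification. It would be interesting to relate our equivalence to the global quantum Betti Langlands functor of Bogdanova \cite{Bog}. Taking traces should lead to the case of curves of genus one.

\subsection{Structure}
Section \ref{sec:soergel} collects properties of affine $K$-theory Soergel bimodules and proves the comparison criterion. Section \ref{sec:quantum} introduces the quantum categories and computes global sections. Sections \ref{sec:O} and \ref{sec:HC} give the Soergel descriptions of $\cM$ and $\cS$. The main theorem is proved in Section \ref{sec:main}.

\subsection{Notations}
The simple roots of $G$ are $\alpha_i$ for $i\in I=\{1,\dots,r\}$, the fundamental weights are $\varpi_i$, and $\rho=\sum\varpi_i$. We put $q_\beta=q^{(\beta,\beta)/2}$ and $q_i=q_{\alpha_i}$. Weights are ordered by dominance. A weight $\xi$ is \emph{deep} if all $\langle\xi,\alpha_i^\vee\rangle$ are sufficiently negative for the objects at hand. The fraction field of $R$ is $Q$, and $k(\p)$ is the residue field of a prime $\p$. Finitely generated projective modules over $A$ and $R$ are free by \cite{Sw}. Derived categories and categories of complexes are regarded as stable $\infty$-categories.

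\section{Affine $K$-theory Soergel bimodules}\label{sec:soergel}
This section fixes our conventions for the categories $\cH$, $\cN$ and $\Hs$, and characterizes $\cN$ by a short list of axioms.

\subsection{Walls}
For every prime $\p\subset R$, a comparison of Krull dimensions gives
\begin{equation}\label{eq:rank}
\operatorname{rk}\{\xi\in\widehat X\mid e^\xi-1\in\p\}\leq\operatorname{ht}\p.
\end{equation}
A \emph{wall} is a prime $\p$ of height one which contains $e^\beta-q_\beta^{2n}$ for some $\beta\in\Phi$ and $n\in\Z$. It determines the reflection $s_\p=t_{n\beta}s_\beta$. Two weights $\lambda\neq\mu$ are \emph{linked at $\p$} if $\p$ is a wall and $Wt_\lambda s_\p=Wt_\mu$. Explicitly, this means
\begin{equation}\label{eq:linked}
\lambda=\mu-m\beta\quad\text{and}\quad t_{-\mu}(e^\beta)\equiv q_\beta^{2m}\pmod\p .
\end{equation}
At a given wall, each weight is linked to at most one other weight.

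\begin{lemma}\label{lem:linked}
Let $\p$ be a prime of height at most one with $\p\cap A=0$, and let $0\neq\lambda-\mu\in\Z\Phi$. If $t_{-\lambda}(z)\equiv t_{-\mu}(z)\pmod\p$ for all $z\in Z$, then $\lambda$ and $\mu$ are linked at $\p$.
\end{lemma}
\begin{proof}
Two homomorphisms $R\to k(\p)$ which agree on $Z$ differ by an element of $W$. So there is an element $t=t_{-\mu}wt_\lambda\neq1$ with $t(f)\equiv f\pmod\p$ for all $f\in R$. Write $t=t_\nu w$, where $\nu\in\Z\Phi$. The group $(t-1)\widehat X$ has rank one by \eqref{eq:rank}, and it meets $\Z\epsilon$ trivially since $\p\cap A=0$. Hence $w=s_\beta$ is a reflection and $t$ fixes $\beta^\perp$, so $\nu=n\beta$. As $\beta^\vee\colon X\to\Z$ is surjective, $\p$ contains $e^\beta-q_\beta^{2n}$, and $t=s_\p$.
\end{proof}

Consider the Demazure operators $\partial_i=(1-e^{\alpha_i})^{-1}(1-e^{\alpha_i}s_i)$ on $R$. The ring $R$ is free over $Z$, and $\End_Z(R)$ is generated by $R$ and the $\partial_i$, subject to the braid relations and to
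\begin{equation}\label{eq:demazure}
\partial_i^2=\partial_i,\qquad \partial_if-s_i(f)\partial_i=\frac{f-s_i(f)}{1-e^{\alpha_i}}\quad(f\in R),
\end{equation}
see \cite{HLS}. The operator $\partial_{w_0}$ is a projection of $R$ onto $Z$. By Morita theory, every $\End_Z(R)$-module $N$ satisfies
\begin{equation}\label{eq:morita}
N=\partial_{w_0}(N)\otimes_ZR.
\end{equation}

\subsection{Hecke categories}\label{sec:hecke}
We write tensor products of bimodules by juxtaposition. For a simple reflection $s\in W_e$ put $\sB_s=R\otimes_{R^s}R$. For $x\in W_e$ let $R_x$ be $R$ with the right action twisted by $x$, and abbreviate $R_\lambda=R_{t_\lambda}$. The left action of $z$ on $R_\lambda$ is then the right action of $t_{-\lambda}(z)$.

\emph{Bott--Samelson bimodules} are products of the $\sB_s$ and of the $R_\omega$ with $\ell(\omega)=0$. \emph{Soergel bimodules} are the summands of their finite sums. One example is $\sB_W=R\otimes_ZR$, because the equivariant $K$-theory of the flag variety of $G$ is a summand of that of a Bott--Samelson resolution.

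Let $o$ and $o'$ denote $R$ as a $(Z,R)$-bimodule and as an $(R,Z)$-bimodule. They are biadjoint, since $Z\subset R$ is a Frobenius extension, see \cite{EE2}. Moreover $o'o=\sB_W$ and $oo'\cong Z^{\oplus|W|}$. For a Soergel bimodule $\sB$, we call the summands of $o\sB$ \emph{singular} and those of $o\sB o'$ \emph{spherical} Soergel bimodules. Bounded complexes of the three kinds of bimodules form $\cH$, $\cN$ and $\Hs$. The first two are $R$-linear through the right action. We denote by $\K$ the evident functors to the derived categories of bimodules.

The standard and costandard objects $\Delta_x,\nabla_x\in\cH$ are the products, along a reduced expression, of $R_\omega$ and of the complexes
$$\Delta_s=[\sB_s\to R],\qquad\nabla_s=[R\to\sB_s],$$
with $\sB_s$ in degree zero. By \cite[Section 6]{EE1} they are independent of the expression, and
$$\Delta_x^{-1}\cong\nabla_{x^{-1}},\qquad \K\Delta_x\cong\K\nabla_x\cong R_x,\qquad \Delta_s\sB_s\cong\sB_s\cong\sB_s\Delta_s.$$
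Furthermore $\RHom(\Delta_x,\nabla_y)$ is $R$ if $x=y$ and zero otherwise. We call $F_x=\RHom(\Delta_x,F)$ a \emph{costalk} of $F$. Each $F$ has a finite filtration with pieces $\nabla_x\otimes_RF_x$, in which smaller $x$ come first. So $F$ has a $\nabla$-flag if and only if its costalks are projective modules in degree zero. Since $\nabla_x\sB_s$ is an extension of $\nabla_x$ and $\nabla_{xs}$, and similarly on the other side and for $\Delta_x$, we have the usual consequences.
\begin{enumerate}
\item[(H1)] Convolution with a Soergel bimodule, on either side, preserves $\nabla$-flags and $\Delta$-flags. For each $F$ there is a finite set $\Sigma\subset W_e$ such that, for all $y$, the costalks of $F\nabla_y$ and $\nabla_yF$ vanish outside $\Sigma y$ and $y\Sigma$, respectively.
\item[(H2)] An object with a $\nabla$-flag receives a map from a sum of Bott--Samelson bimodules whose fiber has a $\nabla$-flag.
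\item[(H3)] $\RHom(\nabla_x,\nabla_y)$ is a finite complex of finite free $R$-modules in degrees $\geq0$. It vanishes unless $y\leq x$.
\end{enumerate}

For a simple reflection $s\in W$ we have $o\Delta_s\cong o\cong o\nabla_s$. Hence $\bD_x=o\Delta_x$ and $\bN_x=o\nabla_x$ depend only on $Wx$. The complex $\RHom(\bD_x,\bN_y)=\RHom(\Delta_x,\sB_W\nabla_y)$ is $R$ if $Wx=Wy$ and zero otherwise. So the same statements hold in $\cN$, with cosets in place of elements.

\subsection{Wakimoto objects}
If $\lambda$ is antidominant, then $t_\lambda$ is minimal in $t_\lambda W$, and lengths add for products of such translations. We put $J_\lambda=\nabla_{t_\lambda}$ and extend this to all weights by $J_{\lambda+\mu}\cong J_\lambda J_\mu$. Then $J_\lambda=\Delta_{t_\lambda}$ for dominant $\lambda$. For $s=s_i$, the Bernstein relations in the braid group give
\begin{equation}\label{eq:bernstein}
J_\xi\nabla_s\cong\nabla_sJ_\xi\ \text{ if }s\xi=\xi,\qquad J_\lambda\Delta_s\cong\nabla_sJ_{s\lambda}\ \text{ if }\lambda=-\varpi_i.
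\end{equation}
Let $\cW\subset\cN$ be the closure under extensions of the objects $\bJ_\lambda=oJ_\lambda$.

\begin{lemma}\label{lem:wakimoto}
An object $N\in\cN$ lies in $\cW$ if and only if $NJ_\xi$ has a $\nabla$-flag for deep $\xi$. In particular, $\cW$ is closed under summands, contains the singular Soergel bimodules and is stable under spherical Soergel bimodules.
\end{lemma}
\begin{proof}
By (H1), the costalks of $NJ_\xi$ are supported on cosets $Wt_\lambda$ with $\lambda-\xi$ in a fixed finite set. For deep $\xi$ these $\lambda$ are antidominant, so $\bN_{t_\lambda}=\bJ_\lambda$. This proves the criterion. The other claims follow from it and (H1).
\end{proof}

\subsection{Verma systems}
Let $\cC$ be an $R$-linear stable category which is generated, as a thick subcategory, by objects $D_\lambda$ for $\lambda\in X$. Let $\V\colon\cC\to D(Z\otimes_AR)$ be an exact $R$-linear functor with $\V D_\lambda\cong R_\lambda$. Put $C_{\lambda\mu}=\RHom(D_\lambda,D_\mu)$, and let $\cC^\Delta$ be the closure of the $D_\lambda$ under extensions.

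\begin{definition}
These data form a \emph{Verma system} if the following hold.
\begin{enumerate}
\item[(V1)] $C_{\lambda\mu}$ is a finite complex of finite free $R$-modules in degrees $\geq0$. It vanishes unless $\lambda\leq\mu$, and $C_{\lambda\lambda}=R$.
\item[(V2)] Let $\lambda<\mu$ and $\operatorname{ht}\p\leq1$. If $\lambda$ and $\mu$ are not linked at $\p$, then $(C_{\lambda\mu})_\p=0$. If they are linked, then $H^1(C_{\lambda\mu})_\p\cong k(\p)$.
\item[(V3)] If $\operatorname{ht}\p\leq2$, the map $H^0(C_{\lambda\mu}\otimes_Rk(\p))\to k(\p)$ induced by $\V$ is injective.
\item[(V4)] For $M,M'\in\cC^\Delta$ there is a fiber sequence $M''\to P\to M$ in $\cC^\Delta$ with $\Ext^{>0}(P,M')=0$.
\end{enumerate}
\end{definition}

By (V1), $\cC^\Delta$ is an ordinary exact category.

\begin{proposition}\label{prop:comparison}
For a Verma system, $\V$ is fully faithful on $\cC^\Delta$ and $D^b(\cC^\Delta)\simeq\cC$. The essential image of $\cC^\Delta$ in $(Z,R)$-bimodules, with its exact structure, is the same for all Verma systems.
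\end{proposition}
\begin{proof}
Let $M\in\cC^\Delta$. Then $\V M$ is free over $R$. By (V2), $\V M\otimes_RQ$ is a direct sum of components indexed by weights $\mu$, on which $z\in Z$ acts by $t_{-\mu}(z)$.

Suppose that no $D_\mu$ with $\mu\leq\lambda$ occurs in $M$. By (V1), every nonzero object of $\cC^\Delta$ is an extension of some $D_\lambda^{\oplus m}$ by a shorter object $M$ of this kind. We compute these extensions. Let $C(M)$ be the cone of $\RHom(D_\lambda,M)\to\V M$ and put $L=H^0C(M)$. The module $\Hom(D_\lambda,M)$ is torsion free and generically zero, so it vanishes. Hence $H^{-1}C(M)=0$, and there is an exact sequence
$$0\to\V M\to L\to\Ext^1(D_\lambda,M)\to0.$$

We claim that $L$ is reflexive. At a prime $\p$, represent $C(M)$ by a minimal complex $F^\bullet$ of free modules. It lies in degrees $\geq-1$, and
$$0\to F^{-1}\to\ker(F^0\to F^1)\to L_\p\to0$$
is exact. The middle term has depth at least $\min(2,\operatorname{ht}\p)$. If $\operatorname{ht}\p\leq2$, then $F^{-1}=0$ by (V3). Otherwise $F^{-1}$ has depth at least three, so $L_\p$ has depth at least two. This proves the claim.

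Thus $L\subset\V M\otimes_RQ$ is the intersection of its localizations at primes $\p$ of height one. By (V2), $M_\p$ is a direct sum over linkage classes. Only the class of $\lambda$ contributes to $\Ext^1(D_\lambda,M)_\p$, and that summand is a sum of copies of $D_\mu$ for the weight $\mu$ linked to $\lambda$, if there is one. By (V2), $L_\p$ is obtained from $\V M_\p$ by multiplying its $\mu$-component by $\p^{-1}$. Therefore $L$ depends only on the bimodule $\V M$.

For $y\in L$ let $M\to M_y\to D_\lambda$ be the corresponding extension. Since $C(D_\lambda)=0$, we have $C(M_y)=C(M)$. The resulting map $\V M_y\to L$ is the projection along the $\lambda$-component. Hence, up to the sign of $y$,
$$\V M_y=\V M+R\cdot(y,1)\subset(\V M\oplus R_\lambda)\otimes_RQ.$$
Extensions of $D_\lambda^{\oplus m}$ are described in the same way by $m$ elements of $L$. By induction, the essential image does not depend on the system.

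The formula also shows that $\V$ is injective on $\Ext^1(D_\lambda,D_\mu)$, and $\V$ is bijective on $\Hom(D_\lambda,D_\mu)$. By the five lemma both properties pass to all of $\cC^\Delta$. A short complex in $\cC^\Delta$ is a fiber sequence if and only if it is exact on the multiplicity space of each $D_\lambda$. These spaces are subquotients of $\V M$ for a filtration defined by its generic components. So the exact structure does not depend on the system either.

Finally, $D^b(\cC^\Delta)\to\cC$ is bijective on $\Hom$ and $\Ext^1$ between objects of $\cC^\Delta$. By (V4) and dimension shifting it is fully faithful, and by (V1) its image is thick.
\end{proof}

\begin{lemma}\label{lem:Nverma}
The category $\cN$, the objects $\bJ_\lambda$ and the functor $\K$ form a Verma system.
\end{lemma}
\begin{proof}
The $\bJ_\lambda$ generate by Lemma \ref{lem:wakimoto}. Right convolution with $J_\xi$ twists the $R$-linear structure by $t_\xi$ and is compatible with linkage. So we may assume that all weights in question are antidominant. Then (V1) follows from (H3), since the Bruhat order on $W\backslash W_e/W$ is the dominance order on dominant weights.

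(V2) Let $x$ be minimal in $Wt_\lambda$. The map $\Delta_s\to\sB_s\to\nabla_s$ has cone $[R\to R]$, with differential $1-e^{\alpha_s}$ up to a unit. Taking products gives a map $\iota\colon\bD_x\to\bN_x$ which is invertible away from the walls. Up to a unit, $\K\iota$ is the product of the equations of the reflections $t$ with $xt<x$. In particular $(C_{\lambda\mu})_\p=0$ if $\p$ is not a wall. The cohomology of $C_{\lambda\mu}$ is killed by all $t_{-\lambda}(z)-t_{-\mu}(z)$, so Lemma \ref{lem:linked} gives the vanishing at walls.

Suppose that $\lambda<\mu$ are linked at $\p$. Then $xs_\p<x$, so $\K(\operatorname{cone}\iota)_\p=k(\p)$. By Lemma \ref{lem:linked} again, the only costalk of $(\operatorname{cone}\iota)_\p$ is at $Wt_\mu$. So this cone is $\bJ_\mu\otimes_Rk(\p)$, and
$$(C_{\lambda\mu})_\p=\RHom(\operatorname{cone}\iota,\bJ_\mu)_\p=k(\p)[-1].$$

(V3) Put $N=\bJ_\mu\otimes_RR/\p$. It suffices to show that $\K$ is injective on $\Hom(\bJ_\lambda,N)$. By (H2) and (H3), this group embeds into $\Hom(o\sB,N)$ for a sum $\sB$ of Bott--Samelson bimodules. By adjunction we may pass to $\Hom(o,N\sB^\vee)$, where $\sB^\vee$ is the dual of $\sB$. Since $N\cong(o\otimes_RR/t_\mu\p)\nabla_{t_\mu}$, the costalks of $N\sB^\vee$ lie in degree zero by (H1). So $\K$ turns the filtration by costalks into a filtration by submodules. Its first step is $\Hom(o,N\sB^\vee)$.

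(V4) We may assume that $M$ and $M'$ have $\nabla$-flags. Choose $M''\to P\to M$ as in (H2). Then $P\in\cW$ and $\Ext^{>0}(P,M')=0$. For deep $\xi$, the object $M''J_\xi$ is a complex of singular Soergel bimodules in degrees $\leq0$, so its costalks lie in degrees $\leq0$. They are also fibers of maps between free modules in degree zero. Hence they are projective in degree zero, and $M''\in\cW$.
\end{proof}

\section{Quantum category $\cO$ and Harish-Chandra bimodules}\label{sec:quantum}
In this section we define $\cS$ and $\cM$ and compare their morphism spaces.

\subsection{Quantum groups}
Let $U^+$ be the $A$-algebra generated by Lusztig's divided powers $E_i^{(n)}$. The category $\Rep_qB$ consists of the $X$-graded locally nilpotent $U^+$-modules. On a tensor product, $E_i$ acts by $E_i\otimes1+K_i\otimes E_i$, where $K_i=q^{(\alpha_i,\lambda)}$ in degree $\lambda$. Let $A_\lambda$ be the module of rank one and degree $\lambda$. For $J\subset I$, let $\Rep_qP_J$ be the category of integrable modules over the corresponding parabolic subalgebra. A module is \emph{finite} if it is free of finite rank over $A$. We use the following standard facts, see \cite{APW,Wo,RH} for the first and \cite{Lu,Kan} for the others.
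\begin{enumerate}
\item[(Q1)] Restriction from $P_J$ to $B$ is fully faithful on bounded derived categories. Its right adjoint $\sD_J$ satisfies the tensor identity. If $\lambda$ is $J$-antidominant, $\sD_JA_\lambda$ is the dual Weyl module of the Levi subgroup with lowest weight $\lambda$. If $\langle\lambda,\alpha_i^\vee\rangle>0$, the weights of $\sD_iA_\lambda$ lie strictly between $s_i\lambda$ and $\lambda$.
\item[(Q2)] The coordinate ring $\cO_q(G)$ is the union of the duals of the generalized $q$-Schur algebras. These are split quasi-hereditary over $A$, with the Weyl modules as standard modules.
\item[(Q3)] Tensor products and restriction to Levi subgroups preserve Weyl filtrations.
\end{enumerate}
A finite module is \emph{tilting} if it and its dual have Weyl filtrations. For each dominant weight there is a tilting module having it as highest weight, with multiplicity one. Any such family generates all tilting modules under sums and summands.

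\subsection{The universal category $\cO$}\label{sec:defO}
Let $\cO$ be the Drinfeld center of $\Rep_qB$. Its objects are modules $M$ with a half-braiding $b_{M,Y}\colon M\otimes Y\to Y\otimes M$. Equivalently, they are Yetter--Drinfeld modules over $\cO_q(B)$. So $M$ carries commuting actions of $R$ and of the graded dual algebra $U^-$ of $U^+$. We normalize them by
$$b_{M,Y}^{-1}(y\otimes m)=k_\mu m\otimes y-\sum_iF_ik_\mu m\otimes E_iy+\cdots,\qquad k_\mu m=e^{-\mu}q^{(\mu,2\rho-\lambda)}m,$$
for $y\in Y_\mu$ and $m\in M_\lambda$. The algebra $U^-$ is an $A$-form of the negative half of the quantum group, and $U^-_{-n\alpha_i}=AF_i^n$. The action of $R$ commutes with $U^+$, and
\begin{equation}\label{eq:relations}
[E_i,F_j]=\delta_{ij}(K_i-K_i'),\qquad K_i'=k_{\alpha_i}=e^{-\alpha_i}q_i^2K_i^{-1}.
\end{equation}
On a tensor product, $F_i$ acts by $1\otimes F_i+F_i\otimes K_i'$.

The $R$-matrix gives a braided functor $\Rep_qG\to\cO$. On its image $K_i'=K_i^{-1}$, and $F_i$ is $q_i-q_i^{-1}$ times the usual generator. For $V\in\Rep_qG$, the functor $V\otimes-$ on $\cO$ is $R$-linear.

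The module $A_\mu$ becomes an object of $\cO$ with $k_\nu=q^{(\nu,\mu)}$ and trivial action of $U^-$. We put $M\langle\mu\rangle=M\otimes A_\mu$. On this module $u\in U^-_{-\nu}$ acts by $q^{(\nu,\mu)}u\otimes1$, and $f\in R$ acts by $t_\mu(f)\otimes1$. The double braiding of $A_\mu$ with $V\in\Rep_qG$ is trivial.

The forgetful functor $\cO\to\Rep_qB$ has the exact left adjoint
$$\ind(Y)=\int^{Y'}Y'^*\otimes Y\otimes Y'\cong U^-\otimes R\otimes Y,$$
where $Y'$ runs over finite modules. The \emph{Verma modules} are $M(\lambda)=\ind(A_\lambda)=M(0)\langle\lambda\rangle$, with generators $m_\lambda$. For finite $V\in\Rep_qG$ we have $\ind(V)=V\otimes M(0)$. Let $\cO^\Delta$ be the category of modules with a finite Verma flag. By induction on maximal weights, these are the objects which are finitely generated projective over $U^-\otimes R$. We define $\cM$ as the thick subcategory of $D^b(\cO)$ generated by $\cO^\Delta$.

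\begin{lemma}\label{lem:V14}
The Verma modules satisfy \textup{(V1)} and \textup{(V4)}. In particular $\cM=D^b(\cO^\Delta)$.
\end{lemma}
\begin{proof}
The complex $\RHom_\cO(M(\lambda),M)=\RHom_B(A_\lambda,M)$ is the degree $\lambda$ part of the bar complex $\Hom_A((U^+_{>0})^{\otimes\bullet},M)$. This gives (V1). For (V4), take $P=\ind(Y)$, where $Y$ is the free $U^+$-module on generators of $M$, modulo all weights of sufficiently large height. The kernel of $P\to M$ is projective over $U^-\otimes R$. The last claim follows by dimension shifting, as in Proposition \ref{prop:comparison}.
\end{proof}

A vector is \emph{singular} if it is homogeneous, nonzero and killed by $U^+_{>0}$. The quantum Casimir operator \cite[6.1]{Lu} is a sum over dual bases of $U^-$ and $U^+$, so it is defined over $A$. It gives an endomorphism $\theta$ of the identity functor of $\cO$ which acts on singular vectors of degree $\lambda$ by
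$$\theta_\lambda=e^\lambda q^{(\lambda,\lambda)}.$$

\subsection{Harish-Chandra bimodules}
Let $\cL=\int^VV^*\otimes V\in\Rep_qG$ be the reflection equation algebra. It acts on each $M\in\cO$ through the double braiding,
$$V^*\otimes V\otimes M\xrightarrow{1\otimes b_{M,V}b_{V,M}}V^*\otimes V\otimes M\xrightarrow{\mathrm{ev}\otimes1}M.$$
The free modules $V\otimes\cL$ form a monoidal category, with $\Hom_\cS(V,V')=\Hom_G(V,V'\otimes\cL)$, which acts on $\cO$ by $V\otimes-$. We refer to \cite{BBJ}; the constructions only use braidings and duals, so they apply over $A$. The action commutes with the shifts $\langle\mu\rangle$.

By (Q2) and (Q3), $\cL$ has a filtration by dual Weyl modules. So there are no higher extensions between free modules on tilting modules. If $\cS^{\mathrm{tilt}}$ denotes the category of their summands, then $\cS=\Ch^b(\cS^{\mathrm{tilt}})$. The exact action of $\cS^{\mathrm{tilt}}$ on $\cO^\Delta$ defines the action of $\cS$ on $\cM$.

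The vector $m_0$ is $B$-invariant. Hence acting on $m_0$ gives the canonical map of coends
\begin{equation}\label{eq:coends}
\cL=\int^VV^*\otimes V\longrightarrow\int^YY^*\otimes Y=M(0).
\end{equation}
The quantum trace of $A_\mu$ maps to $q^{(\mu,2\rho)}k_\mu^{-1}m_0=e^\mu m_0$. So the quantum trace of $V$ acts on $M(0)$ by the character of $V$. The traces of the Weyl modules form a basis of $\End_\cS(1)$, and we obtain $\End_\cS(1)=Z$. An element $z\in Z$ acts on $M(\lambda)$ by $t_{-\lambda}(z)$.

\begin{lemma}\label{lem:blocks}
Let $\lambda<\mu$ and $\operatorname{ht}\p\leq1$. Then $\Ext^*(M(\lambda),M(\mu))_\p$ is killed by $\p$, and it vanishes unless $\lambda$ and $\mu$ are linked at $\p$.
\end{lemma}
\begin{proof}
This module is killed by $\theta_\lambda-\theta_\mu$ and by all $t_{-\lambda}(z)-t_{-\mu}(z)$. The ring $R/(\theta_\lambda-\theta_\mu)$ is the group ring of an abelian group, hence reduced, and it is free over $A$. So if $\p$ contains $\theta_\lambda-\theta_\mu$, then this element generates $\p R_\p$ and $\p\cap A=0$. Now apply Lemma \ref{lem:linked}.
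\end{proof}

\subsection{Demazure functors}
Let $\cP_J\subset D^b(\Rep_qP_J)$ be the thick subcategory generated by the finite modules. By (Q1) it is a full subcategory of $\cP=\cP_\emptyset$. The following facts are familiar for algebraic groups. We include a proof, which uses weight polytopes as in \cite{vdK}.

\begin{lemma}\label{lem:demazure}
\begin{enumerate}
\item The $A_\lambda$ with $\lambda$ $J$-antidominant generate $\cP$ as a thick $\cP_J$-module. For $J=I$, finitely many of them suffice.
\item If $s_{i_1}\cdots s_{i_m}$ is a reduced expression of the longest element of $W_J$, the natural map $\sD_J\to\sD_{i_1}\cdots\sD_{i_m}$ is an isomorphism on $\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
We measure a weight by the length of its projection to the span of the $\alpha_j$ with $j\in J$.

(1) Given $\lambda$, choose $w\in W_J$ such that $w^{-1}\lambda$ is $J$-dominant. Suppose that $\langle w^{-1}\lambda,\alpha_j^\vee\rangle\geq2$ for some $j\in J$. Let $V$ be the Weyl module of the Levi subgroup with highest weight $\varpi_j$ and put $\mu=\lambda-w\varpi_j$. Then $\lambda$ occurs once in $A_\mu\otimes V$, while $\mu$ and all other weights of $A_\mu\otimes V$ are shorter than $\lambda$. By induction, the weights of bounded length generate. Tensoring with a deep character gives the claim.

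(2) Write $\sD=\sD_{i_1}\cdots\sD_{i_m}$. By (1) it suffices to evaluate on $A_\lambda$ for $J$-antidominant $\lambda$. Let $Y_0$ be the kernel of $\sD_JA_\lambda\to A_\lambda$. We must show that $\sD Y_0=0$. Let $\Pi$ be the set of weights of $\sD_JA_\lambda$ and $\lambda^+$ its largest element. The functor $\sD_i$ and its left adjoint $\sD_i^L(Y)=(\sD_iY^*)^*$ preserve complexes $Y$ with weights in $\Pi$. For such $Y$ and $\nu\in W_J\lambda$, (Q1) gives
\begin{equation}\label{eq:extremal}
(\sD_iY)_\nu\cong Y_{\min(\nu,s_i\nu)},\qquad(\sD_i^LY)_\nu\cong Y_{\max(\nu,s_i\nu)}.
\end{equation}
Moreover $\RHom(A_{\lambda^+},Y)=Y_{\lambda^+}$ and $\RHom(Y,A_\lambda)=(Y_\lambda)^*$.

It is enough to prove that $\RHom(A_\mu,\sD Y_0)=0$ for all $\mu\in\Pi$. For $\mu=\lambda^+$ this complex is $(\sD Y_0)_{\lambda^+}=(Y_0)_\lambda=0$. Let $\mu\neq\lambda^+$. Then $\RHom(A_\mu,\sD A_\lambda)=0$ by adjunction and \eqref{eq:extremal}. It remains to see that $(\sD_J^LA_\mu)_\lambda=0$. If $\mu$ is $J$-dominant, $\sD_J^LA_\mu$ is a Weyl module which does not have the weight $\lambda$. Otherwise $\sD_J^LA_\mu=\sD_J^L\sD_i^LA_\mu$ for an $i$ such that all weights of $\sD_i^LA_\mu$ are shorter than $\mu$, and we conclude by induction.
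\end{proof}

\subsection{Global sections}
The next theorem computes the derived induction of $M(0)$ from $B$ to $G$. At complex roots of unity, such a formula was conjectured by Tanisaki, who proved it for prime power orders and in type $A$ \cite{Ta1,Ta2}. The argument adapts the descent method of \cite{HLS} from equivariant $K$-theory to Hochschild homology.

\begin{theorem}\label{thm:sections}
For tilting modules $T,T'$, the action on $M(0)$ gives an isomorphism
$$\Hom_\cS(T,T')\otimes_ZR\xrightarrow{\ \sim\ }\RHom_\cO(T\otimes M(0),T'\otimes M(0)).$$
\end{theorem}
\begin{proof}
By duality we may assume that $T'=1$. Consider the Hochschild homology over $A$
$$H_J=HH_*\big(\cP_J;\ \RHom(-\otimes T,-)\big).$$
A right $\cP_I$-linear exact functor $\cP_J\to\cP_{J'}$ induces a map $H_J\to H_{J'}$. This is compatible with composition and additive in fiber sequences of such functors, see \cite{HSS}. In particular, tensoring on the left makes $H_J$ a module over $K_0(\cP_J)\otimes A=R^{W_J}$. The map $H_J\to H_\emptyset$ is split injective, and $\sD_J$ induces a projection onto its image.

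We first identify $H_I$ and $H_\emptyset$. In both cases $\cP_J$ is an increasing union of categories $\Perf(S)$, where the $S$ are split quasi-hereditary $A$-algebras whose duals exhaust the coordinate ring. For $J=I$ this is (Q2). For $J=\emptyset$ one truncates to finite convex subsets of the poset $X$. Each $S$ is perfect as a bimodule over itself, and $\RHom(Y\otimes T,Y')=\RHom(T,Y^*\otimes Y')$. So $\Perf(S)$ contributes
$$\RHom(T,S^*\otimes^L_SS)=\RHom(T,S^*).$$
Passing to the colimit gives
$$H_I=\Ext^*_G(T,\cL)=\Hom_\cS(T,1),\qquad H_\emptyset=\Ext_B^*(T,M(0))=\Ext^*_\cO(T\otimes M(0),M(0)).$$
The map $H_I\to H_\emptyset$ is induced by \eqref{eq:coends}. The functor $A_\mu\otimes-$ acts on $M(0)=\int^YY^*\otimes Y$ by inserting the quantum trace of $A_\mu$, that is, by $e^\mu$. So the two $R$-module structures on $H_\emptyset$ agree.

Now fix $i\in I$. We have $\sD_iA_{\varpi_i}=0$. Tensoring with the modules of rank two for the Levi subgroup shows that $\cP_i$ and $A_{\varpi_i}\otimes\cP_i$ generate $\cP$. So they form a semiorthogonal decomposition, and additivity gives
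$$H_\emptyset=H_i\oplus e^{\varpi_i}H_i=R\otimes_{R^{s_i}}H_i.$$
The functor $\sD_i$ acts as the projection onto the first summand. This is $\partial_i\otimes1$, since $\partial_i(1)=1$ and $\partial_i(e^{\varpi_i})=0$. So the operators induced by the $\sD_i$ satisfy \eqref{eq:demazure}. By Lemma \ref{lem:demazure} they satisfy the braid relations, and $\partial_{w_0}$ acts as $\sD_I$. Now \eqref{eq:morita} gives $H_\emptyset=H_I\otimes_ZR$.
\end{proof}

\section{Soergel description of category $\cO$}\label{sec:O}
In this section we construct a functor $\V$ which makes $\cM$ a Verma system and is compatible with the action of $\cS$.

\subsection{The $\V$-functor}\label{sec:V}
For any word $i_1,\dots,i_m$, pairing with the monomials $E_{i_1}^{(a_1)}\cdots E_{i_m}^{(a_m)}$ defines, up to powers of $q$, an algebra homomorphism from $U^-$ to a $q$-commutative polynomial ring in $m$ variables. This is Feigin's homomorphism \cite{Ber}, and it is defined over $A$. The monomials span $U^+$, so long words detect any given elements of $U^-\otimes_Ak$, for $k$ a field. Hence $U^-\otimes_Ak$ is a domain.

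Let $\chi$ be the bilinear form with $\chi(\alpha_i,\alpha_j)$ equal to $(\alpha_i,\alpha_j)$, $\tfrac12(\alpha_i,\alpha_i)$ or $0$, according as $i<j$, $i=j$ or $i>j$. Define $\gamma$ by $\chi(\mu,\nu)=(\mu,\gamma\nu)$. Then
$$\chi(\mu,\nu)+\chi(\nu,\mu)=(\mu,\nu),\qquad\chi(X,X)\subset\tfrac1d\Z,\qquad\gamma(\Z\Phi)\subset X,\qquad\langle\gamma\alpha_i,\alpha_i^\vee\rangle=1.$$
Feigin's homomorphism for one of the words $1,\dots,r$ and $r,\dots,1$ gives a linear map $\psi\colon U^-\to A$ with $\psi(1)=\psi(F_i)=1$ and
$$\psi(u'u)=q^{-\chi(\nu',\nu)}\psi(u')\psi(u)\qquad(u'\in U^-_{-\nu'},\ u\in U^-_{-\nu}).$$

\begin{definition}
For $M\in\cO$, let $\V M$ be the quotient of $M$ by the relations
$$[um]=e^{-\gamma\nu}q^{\chi(\nu,\lambda)}\psi(u)[m]\qquad(u\in U^-_{-\nu},\ m\in M_\lambda).$$
It is a $(Z,R)$-bimodule, where $Z=\End_\cS(1)$ acts on the left.
\end{definition}

The relations are compatible with products in $U^-$. So a homogeneous basis of $M$ over $U^-\otimes R$ gives a basis of $\V M$ over $R$. In particular $\V$ is exact on $\cO^\Delta$, hence extends to $\cM$, and $\V M(\lambda)=R_\lambda$.

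The formulas for shifts in Section \ref{sec:defO} show that
$$\tau_\mu\colon\V M\to\V(M\langle\mu\rangle),\qquad[m]\mapsto q^{\chi(\mu,\lambda)}[m\otimes1]\quad(m\in M_\lambda)$$
is well defined. Indeed, both sides of the defining relation are sent to
$$q^{\chi(\mu+\nu,\lambda)-2\chi(\mu,\nu)}e^{-\gamma\nu}\psi(u)[m\otimes1].$$
The map $\tau_\mu$ is a $Z$-linear bijection. It satisfies $\tau_\mu(gf)=\tau_\mu(g)t_{-\mu}(f)$ for $f\in R$, and $\tau_\mu\tau_{\mu'}=q^{\chi(\mu,\mu')}\tau_{\mu+\mu'}$.

\subsection{Monoidal structure}\label{sec:monoidal}
For finite $V\in\Rep_qG$, let $\kappa(V)$ be the set of $R$-linear natural transformations $\V\to\V(V\otimes-)$ of functors on $\cO^\Delta$ which commute with all $\tau_\mu$. It is a $Z$-bimodule through the actions on target and source. It is functorial for morphisms in $\cS$. Composition of natural transformations makes $\kappa$ lax monoidal, and evaluation gives compatible maps
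\begin{equation}\label{eq:evaluation}
\kappa(V)\otimes_Z\V M\to\V(V\otimes M).
\end{equation}
Our goal is to show that they are isomorphisms.

We identify $V\otimes R$ with $\V(V\otimes M(0))$ by $a\otimes f\mapsto[a\otimes m_0]f$. For $g\in V\otimes R$, let $\eta_g$ be the family of $R$-linear maps
$$\V M(\mu)\to\V(V\otimes M(\mu)),\qquad[m_\mu]\mapsto\tau_\mu(g).$$
It commutes with the maps $\tau$. By Lemma \ref{lem:blocks}, every object of $\cO^\Delta$ becomes a sum of Verma modules over $Q$, so $\eta_g$ extends uniquely to a natural transformation over $Q$. Hence $\kappa(V)$ consists of those $g$ for which $\eta_g$ maps $\V M$ into $\V(V\otimes M)$ for all $M\in\cO^\Delta$.

Fix $i$ and abbreviate $\alpha=\alpha_i$, $s=s_i$, $F=F_i$ and $p=q_i$. Let $h$ be the operator on $V$ which acts on $V_\nu$ by $q^{\chi(\alpha,\nu)}$, and put $y=e^{\gamma\alpha}Fh^{-1}\in\End_R(V\otimes R)$. Then $hy=p^{-1}yh$. Consider the $q$-exponential
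$$\mathbf e(y)=\sum_{k\geq0}\frac{(-1)^kp^{-k(k-1)}y^k}{(1-p^{-2})\cdots(1-p^{-2k})},\qquad\mathbf e(y)=(1-y)\,\mathbf e(p^{-2}y).$$
On $V$, the operator $F^k$ is $(p-p^{-1})^k[k]_p!$ times a divided power. So $\mathbf e(y)$ is a unipotent automorphism of $V\otimes R$. Letting $s$ act on the factor $R$, we define the $s$-semilinear involution
\begin{equation}\label{eq:sigma}
\sigma_i=\mathbf e(y)\,s\,\mathbf e(y)^{-1}=\mathbf e(y)\,\mathbf e(e^{-\alpha}y)^{-1}s.
\end{equation}
By \eqref{eq:relations}, the vector $F^nm_\mu$ is singular modulo $t_{-\mu}(e^\alpha)-p^{2n}$. We call the resulting map $M(\mu-n\alpha)\to M(\mu)$, defined modulo this element, a \emph{simple embedding} of type $i$.

\begin{lemma}\label{lem:simple}
If $\phi$ is a simple embedding of type $i$, then $\V\phi$ is an isomorphism and
$$\V(1\otimes\phi)\circ\eta_g=\eta_{\sigma_ig}\circ\V\phi.$$
\end{lemma}
\begin{proof}
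After a shift we may assume that $\mu=0$, so that we work modulo $e^\alpha-p^{2n}$. For $a\in V$ we have
$$F(a\otimes F^km_0)=a\otimes F^{k+1}m_0+p^{2-2n+2k}Fa\otimes F^km_0.$$
The class of the left-hand side is $c_k[ha\otimes F^km_0]$, where $c_k=e^{-\gamma\alpha}p^{-k}$. Therefore
$$[a\otimes F^{k+1}m_0]=c_k\,[(1-p^{2-2n+3k}y)ha\otimes F^km_0].$$
Put $c=c_0\cdots c_{n-1}$. Iterating and moving all factors $h$ to the right gives
$$[a\otimes F^nm_0]=c\prod_{j=0}^{n-1}(1-p^{-2j}y)\,h^na=c\,\mathbf e(y)\,\mathbf e(e^{-\alpha}y)^{-1}h^na.$$
For $V=1$ this says that $\V\phi$ is multiplication by the unit $c$. Now let $g=a\otimes f$. Since $t_{n\alpha}(f)\equiv s(f)$, we have $\eta_g[m_{-n\alpha}]=[h^{-n}a\otimes m_{-n\alpha}]s(f)$. Its image under $\V(1\otimes\phi)$ is $c\,\sigma_i(g)$.
\end{proof}

\begin{theorem}\label{thm:monoidal}
The right $Z$-module $\kappa(V)$ is finitely generated projective, and \eqref{eq:evaluation} is an isomorphism for all $M\in\cO^\Delta$. So $\kappa$ is a monoidal functor from $\cS^{\mathrm{tilt}}$ to $Z$-bimodules, and $\V$ is a module functor along $\kappa$.
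\end{theorem}
\begin{proof}
Call an $A$-algebra map $x\colon R\to\overline{\mathbb Q(v)}$ an \emph{integral point} if $x(e^{\alpha_i})\in q_i^{2\Z}$ for all $i$. These are the products of the points $q^{2\xi}$, for $\xi\in X$, with central elements of $G$. The dominant integral points are dense in $\operatorname{Spec}R$. The integral points on a wall are dense in it, because the center of $G$ meets every component of the kernel of a root.

At an integral point, rescaling the $F_i$ turns the $M(\lambda)$ into ordinary Verma modules with integral highest weights over the generic quantum group. Hence morphism spaces between them have dimension at most one. Each of them is reached from the antidominant Verma module of its block by a chain of simple embeddings, see \cite[Chapter 4]{Jo}.

\emph{Step 1: the $\sigma_i$ define an action of $W$.} At a regular dominant integral point, a reduced expression $w=s_{i_1}\cdots s_{i_m}$ gives a chain of simple embeddings ending in $M(0)$. Up to a scalar, its composite $\phi$ depends only on $w$. By Lemma \ref{lem:simple}, $\V\phi$ is invertible and
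$$\V(1\otimes\phi)\circ\eta_g=\eta_{\sigma_{i_1}\cdots\sigma_{i_m}g}\circ\V\phi.$$
So the value of $\sigma_{i_1}\cdots\sigma_{i_m}g$ at this point depends only on $w$. By density, the braid relations hold.

\emph{Step 2: $\kappa(V)=(V\otimes R)^W$.} Let $M,M'$ be sums of Verma modules, $0\neq\pi\in R$ and $\phi\colon M/\pi\to M'/\pi$. The fiber product
$$M_\phi=\{(m,m')\in M\oplus M'\mid\phi(m)\equiv m'\}$$
is an extension of $M$ by $M'$. By exactness, $\V M_\phi$ and $\V(V\otimes M_\phi)$ are the corresponding fiber products. So $\eta_g$ is integral on $M_\phi$ if and only if it commutes with $\phi$. If $g\in\kappa(V)$, then $\eta_g$ commutes with all simple embeddings. By Lemma \ref{lem:simple}, $\sigma_ig\equiv g$ modulo $e^{\alpha_i}-q_i^{2n}$ for all $n\geq1$. Hence $\sigma_ig=g$.

Conversely, let $g$ be invariant. Since $\V(V\otimes M)$ is free, integrality of $\eta_g$ can be checked at primes $\p$ of height one. By Lemma \ref{lem:blocks}, the localization of an object of $\cO^\Delta$ is a sum of Verma modules and, if $\p$ is a wall, of modules $M_\phi$ with $\pi$ a generator of $\p$. So we must show that $\eta_g$ commutes with every map $\phi\colon M(\lambda)\to M(\mu)$ over $R/\p$, for $\p$ a wall. This can be tested at the integral points of the wall. At such a point, let $\iota_\lambda$ and $\iota_\mu$ be chains of simple embeddings starting from the antidominant Verma module. Then $\phi\iota_\lambda$ is a multiple of $\iota_\mu$. By Lemma \ref{lem:simple}, $\eta_g$ commutes with $\iota_\lambda$ and $\iota_\mu$, and $\V\iota_\lambda$ is invertible. So $\eta_g$ commutes with $\phi$.

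\emph{Step 3: descent.} By \eqref{eq:sigma}, the Demazure operator attached to $\sigma_i$ is $\mathbf e(y)\partial_i\mathbf e(y)^{-1}$, so it preserves $V\otimes R$. By Step 1, $V\otimes R$ is an $\End_Z(R)$-module. Now \eqref{eq:morita} and Step 2 give $\kappa(V)\otimes_ZR=V\otimes R$. Hence $\kappa(V)$ is finitely generated projective, and \eqref{eq:evaluation} is an isomorphism for $M(0)$. By shifts and exactness, it is one for all $M$. The map $\kappa(V)\otimes_Z\kappa(V')\to\kappa(V\otimes V')$ then becomes an isomorphism after $-\otimes_ZR$, so it is an isomorphism.
\end{proof}

\begin{remark}\label{rem:levi}
Lemmas \ref{lem:linked}, \ref{lem:V14} and \ref{lem:blocks} and Sections \ref{sec:V} and \ref{sec:monoidal} apply without change to the Levi subgroup $L$ of $P_i$, with the same $X$ and $\chi$ and with $Z$ replaced by $R^{s_i}$. We use a subscript $L$ for the resulting objects.
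\end{remark}

\subsection{Struktursatz}
For a homomorphism $x\colon R\to k$ to a field, write $M_x=M\otimes_Rk$.

\begin{lemma}\label{lem:singular}
If $\ker x$ has height at most two, then every singular vector of $M(0)_x$ has nonzero image in $\V M(0)_x=k$.
\end{lemma}
\begin{proof}
Call $x$ \emph{bad} if some singular vector has image zero. Equivalently, some nonzero submodule has image zero. We first show that this only depends on $x|_Z$.

Let $T$ be tilting. By Theorem \ref{thm:sections} and (V1), $\RHom(T\otimes M(0),M(0))$ is a projective module in degree zero. So $\Hom(T\otimes M(0),M(0)_x)=\Hom_\cS(T,1)\otimes_Zk$. By Theorem \ref{thm:monoidal}, the effect of $\V$ on this space is the map
\begin{equation}\label{eq:bad}
\kappa\colon\Hom_\cS(T,1)\otimes_Zk\to\Hom_Z(\kappa(T),k),
\end{equation}
which only depends on $x|_Z$. If \eqref{eq:bad} kills a nonzero morphism, then the image of that morphism shows that $x$ is bad. Conversely, suppose that a singular vector of degree $\lambda$ has image zero. It generates a submodule isomorphic to $M(\lambda)_x$, since $U^-\otimes k$ is a domain. Choose $T$ with $T_\lambda\neq0$. Then $\Hom(T\otimes M(0),M(\lambda)_x)$ is the kernel of the specialization at $x$ of a map of finite free $R$-modules with nonzero generic kernel. So it is nonzero, and \eqref{eq:bad} is not injective. We may therefore replace $x$ by any point of its $W$-orbit.

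Suppose that $x(q)$ is not a root of unity. A singular vector of degree $-\nu<0$ forces $x\circ t_\nu$ to lie in the $W$-orbit of $x$, as one sees from the action of $Z$. If this happened at every point of the finite orbit, we would find a point fixed by some $t_\nu$ with $\nu>0$, which is impossible. So we may assume that all singular vectors have degree zero, and then $x$ is not bad.

Suppose that $x(q)$ is a root of unity and that there is a singular vector of degree $-\nu<0$. Then $x$ kills the determinant of the pairing $U^+_\nu\times M(0)_{-\nu}\to R$. By Lemma \ref{lem:blocks}, this determinant is nonzero and its prime factors are walls. So $\ker x$ contains a wall. After moving $x$ by $W$, some $x(e^{\alpha_i})$ is a root of unity. For any singular vector of degree $-\nu'$ at this point, $x(\theta_{-\nu'})=1$, so $x(e^{\nu'})$ is a root of unity as well. By \eqref{eq:rank}, the elements $\epsilon,\alpha_i,\nu'$ are linearly dependent. Hence $\nu'=n\alpha_i$, and the vector is a multiple of $F_i^nm_0$. Its image is nonzero.
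\end{proof}

\begin{theorem}\label{thm:O}
The category $\cM$, the Verma modules and the functor $\V$ form a Verma system. Hence there is an equivalence $\Psi\colon\cM\to\cN$ with $\Psi M(\lambda)=\bJ_\lambda$, which restricts to an exact equivalence $\cO^\Delta\to\cW$ with $\K\Psi\cong\V$.
\end{theorem}
\begin{proof}
Lemma \ref{lem:V14} gives (V1) and (V4). After a shift, Lemma \ref{lem:singular} is (V3). Lemma \ref{lem:blocks} gives the first part of (V2).

Let $\lambda<\mu$ be linked at $\p$. By Lemma \ref{lem:blocks}, $H^1(C_{\lambda\mu})_\p$ is killed by $\p$ and $H^0(C_{\lambda\mu})=0$. So $H^1(C_{\lambda\mu})_\p\cong H^0(C_{\lambda\mu}\otimes k(\p))$, which has dimension at most one by (V3). The field $k(\p)$ contains $\mathbb Q(v)$. By \eqref{eq:linked} and the Shapovalov determinant formula \cite[Proposition 1.9]{DK}, $M(\mu)\otimes k(\p)$ is reducible. So it has a singular vector of degree less than $\mu$, and this degree is $\lambda$ by Lemma \ref{lem:blocks}. This proves (V2).

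The second statement follows from Proposition \ref{prop:comparison} and Lemma \ref{lem:Nverma}.
\end{proof}

\section{Soergel description of Harish-Chandra bimodules}\label{sec:HC}
In this section we determine the image of $\kappa$. For a tilting module $T$ put $N_T=\Psi(T\otimes M(0))\in\cW$, so that $\K N_T=\kappa(T)\otimes_ZR$.

\subsection{Rank one calculations}
\begin{lemma}\label{lem:invariant}
For every tilting module $T$ we have $N_T\sB_W\cong N_T^{\oplus|W|}$.
\end{lemma}
\begin{proof}
Fix $i$, keep the abbreviations $\alpha,s,F,p$, and let $L$ be as in Remark \ref{rem:levi}. We first show that $N_T\sB_s\in\cW$.

Let $Y_0$ be the $L$-module of rank two with weights $\lambda=-\varpi_i$ and $s\lambda$, and basis $a_-$ and $a_+=E_ia_-$. By \eqref{eq:relations}, the vector
$$a_-\otimes m_0-\frac{F(a_+\otimes m_0)}{p(1-e^{-\alpha})}$$
of $Y_0\otimes M_L(0)\otimes_RQ$ is singular. So the $s\lambda$-component of $[a_-\otimes m_0]$ is a unit multiple of $(1-e^{\alpha})^{-1}[a_+\otimes m_0]$. It follows that $\V_L(Y_0\otimes M_L(0))$ is isomorphic to the module of pairs in $R_\lambda\oplus R_{s\lambda}$ which are congruent modulo $1-e^\alpha$. By the description of $\sB_s$ in \cite[Section 2.5]{EE1}, this is $R_\lambda\sB_s$ as an $(R^s,R)$-bimodule.

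Now let $Y=A_\xi\otimes Y_0^{\otimes n}$ with $s\xi=\xi$, viewed as a $P_i$-module. The top $\alpha$-string of weight spaces of $\ind(Y)$ is $Y\otimes M_L(0)$. Its inclusion induces a bijection $\V_L(Y\otimes M_L(0))\to\V(\ind Y)$, since a basis of $Y$ is a basis of both. The bijection respects generic components, so it is $Z$-linear. By Theorem \ref{thm:monoidal} for $L$, we obtain
$$\V(\ind Y)\cong oR_\xi(R_\lambda\sB_s)^n=\K N_n,\qquad\text{where }N_n=\bJ_\xi(J_\lambda\sB_s)^n.$$
We have $N_n\nabla_s\cong N_n$, using \eqref{eq:bernstein} for $n=0$. By \eqref{eq:bernstein} again, $J_\lambda\sB_s$ is an extension of $J_\lambda$ and $\nabla_sJ_{s\lambda}$. So $N_{n+1}$ is an extension of $N_nJ_\lambda$ and $N_nJ_{s\lambda}$, and by induction $N_n\in\cW$. Hence $\Psi(\ind Y)\cong N_n$. Moreover $N_n\sB_s$ is an extension of $N_n$ and $N_n\nabla_s$, so it lies in $\cW$.

By (Q3), the restriction of $T$ to $P_i$ is filtered by tilting $L$-modules. These are summands of sums of modules $Y$ as above. Since $T\otimes M(0)=\ind(T)$, we conclude that $N_T\sB_s\in\cW$.

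We have $\K(N_T\sB_s)=\kappa(T)\otimes_Z\sB_s\cong\K N_T^{\oplus2}$. As $\K$ is fully faithful on $\cW$, this gives $N_T\sB_s\cong N_T^{\oplus2}$ for all simple $s\in W$. So $N_T\sB_W$ is a summand of a sum of copies of $N_T$ and lies in $\cW$. Finally $\K(N_T\sB_W)\cong\K N_T^{\oplus|W|}$.
\end{proof}

\subsection{Quantum Satake equivalence}
\begin{theorem}\label{thm:satake}
The functor $\kappa$ is a monoidal equivalence from $\cS^{\mathrm{tilt}}$ to the category of spherical Soergel bimodules. It induces a monoidal equivalence $\cS\simeq\Hs$, and $\Psi\colon\cM\to\cN$ is an equivalence of module categories.
\end{theorem}
\begin{proof}
By Theorems \ref{thm:sections}, \ref{thm:monoidal} and \ref{thm:O}, the map $\Hom_\cS(T,T')\to\Hom(\kappa T,\kappa T')$ becomes an isomorphism after the faithfully flat extension $Z\to R$. So $\kappa$ is fully faithful.

Choose a total order $\prec$ of type $\mathbb N$ on the antidominant weights such that $\mu>\lambda$ implies $\mu\prec\lambda$. For each $\lambda$ choose a tilting module $T_\lambda$ with lowest weight $\lambda$ of multiplicity one. Let $\cB_{\preceq\lambda}$ be the category of spherical Soergel bimodules supported on the double cosets $Wt_\mu W$ with $\mu\preceq\lambda$. We prove by induction that it consists of the summands of sums of the $\kappa(T_\mu)$ with $\mu\preceq\lambda$. Put $T=T_\lambda$ and $N=N_T$.

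Let $x\in Wt_\mu W$. By Lemma \ref{lem:invariant} and adjunction,
$$\RHom(N,\bN_x)^{\oplus|W|}\cong\RHom(N,o\nabla_xo'o),$$
and the right-hand side only depends on $\mu$. We claim that it has no cohomology in positive degrees. If $\mu\succeq\lambda$, take $x=t_\mu$. By (V1), $\RHom(N,\bJ_\mu)$ is $R$ for $\mu=\lambda$ and zero otherwise. If $\mu\prec\lambda$, then $o\nabla_xo'$ is a complex in degrees $\leq0$ with terms $\sE\in\cB_{\prec\lambda}$. By induction each $\sE o$ is a summand of some $N_{T'}$, so $\Ext^{>0}(N,\sE o)=0$ by Theorem \ref{thm:sections}. This proves the claim. The dual argument, with $\bD_{t_{w_0\mu}}=\bJ_{w_0\mu}$, gives $\Ext^{>0}(\bD_x,N)=0$ for all $x$.

Thus $N$ has no positive extensions with singular Soergel bimodules, in either direction. So the complex $N$ is itself a singular Soergel bimodule. As $\kappa(T)$ is a summand of $No'$, it lies in $\cB_{\preceq\lambda}$.

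Conversely, let $\sE\in\cB_{\preceq\lambda}$. Consider the Verdier quotient $\mathcal Q$ of $\Ch^b(\cB_{\preceq\lambda})$ by $\Ch^b(\cB_{\prec\lambda})$. Let $x$ be minimal in $Wt_\lambda W$, and put $\Delta=o\Delta_xo'$ and $\nabla=o\nabla_xo'$. These objects become isomorphic in $\mathcal Q$, and $\Delta$ is left orthogonal to $\cB_{\prec\lambda}$. Hence
$$\RHom_{\mathcal Q}(\nabla,\nabla)=\RHom(\Delta,\nabla)=\RHom(\bD_x,\bN_x\sB_W)$$
lies in degree zero. The $\nabla$-flag of $\sE o$ now shows that $\sE^{\oplus|W|}=\sE oo'$ is a sum of copies of $\nabla$ in $\mathcal Q$. The same holds for $\kappa(T)^{\oplus|W|}$, with a positive number of copies. So $\sE$ is a summand of some $\kappa(T)^{\oplus m}$ in $\mathcal Q$. Morphisms in $\mathcal Q$ between objects of $\cB_{\preceq\lambda}$ are bimodule maps modulo those factoring through $\cB_{\prec\lambda}$, see \cite[Proposition 8.1.1]{Bon}. Hence $\sE$ is a summand of $\kappa(T)^{\oplus m}\oplus\sE'$ with $\sE'\in\cB_{\prec\lambda}$. This completes the induction.

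By Theorem \ref{thm:monoidal} and Lemma \ref{lem:wakimoto}, both $\V$ on $\cO^\Delta$ and $\K$ on $\cW$ are module functors. So $\Psi\colon\cO^\Delta\to\cW$ is an equivalence of exact module categories over $\cS^{\mathrm{tilt}}$. By the universal properties of $\Ch^b$ and of Verdier quotients, the induced equivalence $\cM=D^b(\cO^\Delta)\to\cN$ is linear over $\Ch^b(\cS^{\mathrm{tilt}})$.
\end{proof}

\section{Quantum Tame Betti Langlands Duality}\label{sec:main}
Let $\Lambda$ be a regular Noetherian $A$-algebra. We extend scalars in the morphism complexes of $\cH$, $\cN$, $\Hs$, $\cS$ and $\cM$ and complete under idempotents. The categories $\cS_\Lambda$ and $\cM_\Lambda$ agree with those defined by the quantum groups over $\Lambda$. This follows from the filtration of $\cL$ by dual Weyl modules and from the bar complex in Lemma \ref{lem:V14}. We put $\Coh_q(\St)_\Lambda=\End_{\cS_\Lambda}(\cM_\Lambda)$.

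By Theorem \ref{thm:satake}, this is the category $\cE=\End_{\cH_{\mathrm{sph},\Lambda}}(\cN_\Lambda)$, and right convolution gives a monoidal functor $\cH_\Lambda\to\cE$. In the proofs we omit the subscript $\Lambda$ and write $R$ for $\Lambda[X]$.

\subsection{Semi-infinite costalks}
Let $F\in\cH$. By (H1), for deep $\xi$ the costalks of $J_\xi F$ are supported on elements $t_{\xi+\nu}w$ with $w\in W$ and $\xi+\nu$ regular antidominant. For these $\nabla_{t_{\xi+\nu}w}=J_\xi J_\nu\nabla_w$. So $F$ has a finite filtration with pieces
$$J_\nu\nabla_w\otimes_Rm_{\nu,w},\qquad m_{\nu,w}\in\Perf(R).$$
The cosets $Wt_{\xi+\nu}w$ are pairwise distinct. Hence $m(F)=\bigoplus m_{\nu,w}$ is the sum of the costalks of $\bJ_\xi F\in\cN$, for every deep $\xi$.

Let $\cA^{\leq a}$ and $\cA^{\geq a}$ consist of the $F$ for which the cohomology of $m(F)$ lies in the indicated degrees. Let $\cH^{\leq a}$ consist of the complexes of Soergel bimodules in degrees $\leq a$. For $F\in\cH^{\leq a}$, the costalks of every $\bN_xF$ lie in degrees $\leq a$ by (H1). In particular $\cH^{\leq a}\subset\cA^{\leq a}$.

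\begin{lemma}\label{lem:gap}
\begin{enumerate}
\item If $F\in\cA^{\leq a}$ and $F'\in\cA^{\geq b}$, then $\RHom(F,F')$ lies in degrees $\geq b-a$.
\item Let $b\geq a+2$ and suppose that $H^jm(F)=0$ for $a<j<b$. Then there is a fiber sequence $F'\to F\to F''$ with $F'\in\cA^{\leq a}$ and $F''\in\cA^{\geq b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from (H3) after convolution with a deep $J_\xi$.

(2) By (1), there are no extensions of an object of $\cA^{\leq a}$ by an object of $\cA^{\geq b}$. So the class of objects admitting such a sequence is closed under extensions. It contains the pieces of $F$, since $R$ is regular and truncations of perfect complexes are perfect.
\end{proof}

\subsection{The main theorem}
\begin{theorem}[Quantum Tame Betti Langlands Duality]\label{thm:main}
The action of $\cH_\Lambda$ on $\cN_\Lambda\simeq\cM_\Lambda$ gives a monoidal equivalence
$$\cH_\Lambda\xrightarrow{\ \sim\ }\Coh_q(\St)_\Lambda.$$
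\end{theorem}
\begin{proof}
\emph{Step 1: approximations.} By Lemma \ref{lem:demazure}(1), finitely many Verma modules generate $\cM$ over $\cS$. So $\cN$ is generated over $\Hs$ by a single object $n=o\sB$, where $\sB$ is a sum of Bott--Samelson bimodules. Let $n^\vee=\sB^\vee o'$ be its biadjoint. Linear functors $\Hs\to\cN$ are the same as objects of $\cN$. Hence, for $n'\in\cN$ and $\Theta\in\cE$, adjunction and linearity give
\begin{equation}\label{eq:adjunction}
\RHom_\cE(n^\vee n',\Theta)=\RHom_\cN(n',n\Theta),\qquad(n^\vee n')\Theta=n^\vee(n'\Theta).
\end{equation}
The first formula also holds in $\cH$. Let $\mathcal J\subset\cH$ be the stable subcategory generated by the objects $n^\vee n'$. It follows that $\cH\to\cE$ is an isomorphism on morphism complexes with source in $\mathcal J$.

Put $P=n^\vee n$. Let $\Gamma_k=[P^{k+1}\to\dots\to P]\in\mathcal J$ be the bar complex of the counit $P\to1$, truncated to degrees $-k,\dots,0$. The full augmented bar complex becomes contractible after left convolution with $n$. Since $n$ generates, $\colim_k\Gamma_k$ is the identity, as a linear functor $\cN\to\Ind\cN$.

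Let $\Theta\in\cE$, and choose $c$ such that $n\Theta$ is a complex in degrees $\leq c$. By \eqref{eq:adjunction}, the sequence $\Gamma_k\Theta$ lifts to a sequence $N_k\in\mathcal J$. The cone of $N_{k-1}\to N_k$ is $P^kn^\vee(n\Theta)[k]\in\cH^{\leq c-k}$, and $n'\Theta=\colim_kn'N_k$ for all $n'\in\cN$. Therefore, for all $x\in W_e$,
\begin{equation}\label{eq:approx}
\text{the cone of }\bN_xN_k\to\bN_x\Theta\text{ has costalks in degrees }<c-k.
\end{equation}

\emph{Step 2: full faithfulness.} Let $F,F'\in\cH$ and take $\Theta=F$, so that $N_k=\Gamma_kF$. By \eqref{eq:approx}, the cone of $\Gamma_kF\to F$ lies in $\cA^{\leq c-k}$. Since $F'\in\cA^{\geq b}$ for some $b$, Lemma \ref{lem:gap}(1) and Step 1 give
$$\RHom_\cH(F,F')=\lim_k\RHom_\cH(\Gamma_kF,F')=\lim_k\RHom_\cE(\Gamma_kF,F')=\RHom_\cE(F,F').$$

\emph{Step 3: a uniform lower bound.} Let $\mathbb D$ send a bimodule to its dual as a right module, with the induced left action. It is a contravariant involution of $\cH$, $\cN$ and $\Hs$ which is compatible with convolution and exchanges $\bD_x$ and $\bN_x$. So for $\Theta\in\cE$, the functor $\Theta^\dagger=\mathbb D\Theta\mathbb D$ lies in $\cE$. Its approximations $N_k^\dagger$ lie in $\cH^{\leq c'}$ for some $c'$ independent of $k$. Convolution with Soergel bimodules preserves $\Delta$-flags. Hence
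$$\RHom(\bD_y,\bN_x\Theta)=\RHom(\bD_x\Theta^\dagger,\bN_y)=\lim_k\RHom(\bD_xN_k^\dagger,\bN_y)$$
lies in degrees $\geq-c'$, for all $x$ and $y$.

\emph{Step 4: essential surjectivity.} By Step 3 and \eqref{eq:approx}, we have $H^jm(N_k)=0$ for $c-k<j<-c'$ and all $k$. Fix $k\geq\max(0,c+c'+2)$. Lemma \ref{lem:gap}(2) gives a map $N_k\to F$ with $F\in\cA^{\geq-c'}$ and fiber in $\cA^{\leq c-k}$. By Lemma \ref{lem:gap}(1) it extends to compatible maps $N_l\to F$ for all $l\geq k$. These define a map $\Theta\to F$ in $\cE$.

The map $m(N_l)\to m(F)$ is an isomorphism on cohomology in degrees $\geq-c'$. Both sides have no cohomology strictly between $c-l$ and $-c'$. So the fiber $N_l'$ of $N_l\to F$ lies in $\cA^{\leq c-l}$. Let $\Theta'\in\cE$ be the fiber of $\Theta\to F$. For every $n'\in\cN$, Lemma \ref{lem:gap}(1) gives
$$\RHom(n\Theta',n')=\lim_l\RHom(nN_l',n')=\lim_l\RHom(N_l',n^\vee n')=0.$$
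Taking $n'=n\Theta'$ shows that $n\Theta'=0$. Since $n$ generates $\cN$, we get $\Theta'=0$ and $\Theta\cong F$.
\end{proof}

The category $\cM$ is graded by $X/\Z\Phi$. Let $\Coh_q(\St)^0$ consist of the functors which preserve this grading. It corresponds to $\cH^0$, so the case $\Lambda=A$ and \eqref{eq:EE} give the following.

\begin{corollary}
There are monoidal equivalences
$$\cH^{\mathrm{mon}}_{\widehat\cD}\simeq\Coh_q(\St)^0\simeq\cH^K_\cD.$$
They identify $v$ with the monodromy along the center on the left, and with the character $\epsilon$ of the loop rotation torus on the right.
\end{corollary}

\end{document}
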